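\documentclass[12pt,letterpaper,leqno]{amsart}
\usepackage{amssymb,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb R}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cV}{\mathcal V}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\bT}{\mathbb T}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sE}{\mathsf E}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\sP}{\mathsf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\kk}{\mathsf k}
\newcommand{\pp}{\mathsf p}
\newcommand{\rr}{\mathsf r}
\newcommand{\one}{\mathbf 1}

\begin{document}
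\title[Derivation of NLS Below the Energy Space]{Derivation of the 3D Cubic NLS Below the Energy Space, Down to the Critical Regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the defocusing cubic nonlinear Schr\"odinger equation (NLS) on $\R^3$ from quantum $N$-body dynamics for condensates of infinite energy. For every scaling exponent $0<\beta<1$ the limit holds for data in the scaling-critical space $H^{1/2}$, and the number of particles outside the condensate stays bounded. At the Gross-Pitaevskii scaling $\beta=1$ it holds in $H^s$ for every $s>1/2$. The convergence rates are polynomial in $N$. They are valid as long as a critical Strichartz norm of the NLS solution is finite and, for scattering solutions, uniformly up to any polynomial time.
\end{abstract}
\maketitle

\section{Introduction}

This paper removes the finite energy hypothesis from the derivation of the cubic NLS
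\begin{equation}\label{NLS}
i\partial_t\phi=-\Delta\phi+b_0|\phi|^2\phi\ \text{ in }\R^{3+1},\qquad \phi(0)=\phi_0,
\end{equation}
from the bosonic $N$-body Schr\"odinger equation
\begin{equation}\label{Nbody}
i\partial_t\psi_N=H_N\psi_N,\qquad H_N=\sum_{j=1}^N-\Delta_{x_j}+\frac1N\sum_{i<j}V_N(x_i-x_j).
\end{equation}
Here $V_N(x)=N^{3\beta}V(N^\beta x)$ with $0<\beta\le1$, and $V\geq0$ is bounded, radial and compactly supported. The coupling is $b_0=\int V$ if $\beta<1$, and $8\pi$ times the scattering length of $V$ if $\beta=1$. In terms of the marginal densities $\gamma_N^{(k)}=\Tr_{k+1,\dots,N}|\psi_N\rangle\langle\psi_N|$, the statement to be proved is
\begin{equation}\label{limit}
\gamma_N^{(k)}(t)\to|\phi(t)\rangle\langle\phi(t)|^{\otimes k}\qquad(N\to\infty).
\end{equation}

Erd\H os, Schlein and Yau \cite{ESY1,ESY2,ESY3} established \eqref{limit} for $\phi_0\in H^1$. Chen and Holmer \cite{CH} showed, for $\beta<2/5$ and short times, that $H^1$ also suffices for a convergence rate. However, $H^1$ is not the threshold set by the equation. The problem \eqref{NLS} is locally well-posed in $H^s$ for $s\ge1/2$ \cite{CW} and ill-posed for $s<1/2$ \cite{CCT}. Half a derivative thus separates the data for which the NLS has been derived from the data for which it defines a flow. The obstacle is that, for singular scalings, the known a priori bounds on $\psi_N$ come from a bounded energy per particle, and below $H^1$ this energy is infinite. We close the gap for $\beta<1$, and we close it up to the endpoint for $\beta=1$.

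The exponent $1/2$ also has a meaning for the $N$-body system. Two particles with relative momentum $p$ collide at a rate proportional to $N^{-2}|p|$. The total number of collisions in the condensate therefore scales like $\|\phi_0\|_{\dot H^{1/2}}^4$. Moreover, $H^{1/2}$ is the weakest Sobolev condition under which, with high probability, none of the $N$ particles in $\phi_0^{\otimes N}$ has momentum comparable to $N$, the inverse scattering length. The proof rests on these two facts.

Our assumptions are as follows.
\begin{itemize}
\item[(a)] $\phi_0\in H^s(\R^3)$ with $\frac12\le s<1$ and $\|\phi_0\|_{L^2}=1$. The solution of \eqref{NLS} belongs to $C(I;H^s)\cap L^8(I;L^4)$, where $I=[0,T_*]$ or $I=[0,\infty)$.
\item[(b)] $\psi_N(0)$ is symmetric and normalized, and has at most $n_0$ particles outside $\phi_0$, with $n_0$ independent of $N$. That is, it lies in the spectral subspace $\{\sum_j(1-|\phi_0\rangle\langle\phi_0|)_j\le n_0\}$.
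\end{itemize}
Condition (a) holds on every compact subinterval of the maximal lifespan of $\phi$. The case $n_0=0$ of (b) is $\psi_N(0)=\phi_0^{\otimes N}$. For $\beta=1$ we also fix $\sigma_0>0$ and set
\[
e_N=\big\|\one(H_N>N^{2-\sigma_0})\psi_N(0)\big\|.
\]

We use an intermediate dynamics. Let $v=V_N/N$, let $f$ solve $(-2\Delta+v)f=0$ with $f\to1$ at infinity, and put $U=V_Nf$. The Hartree type NLS (H-NLS) is
\begin{equation}\label{HNLS}
i\partial_t\phi_N=-\Delta\phi_N+(U*|\phi_N|^2)\phi_N .
\end{equation}

\begin{theorem}[Main Theorem]\label{main}
Assume (a) and (b). Let $A\geq 1$ and $I_N=I\cap[0,N^A]$. The following estimates hold for all $k$ and all large $N$, with $C$ independent of $k$ and $N$.

(i) Let $0<\beta<1$ and $s\ge\frac12$. Then
\[
\sup_{t\in I_N}\Tr\Big|\gamma_N^{(k)}(t)-|\phi(t)\rangle\langle\phi(t)|^{\otimes k}\Big|\le C\sqrt k\,\big(N^{-\beta s}+N^{\beta-1}+N^{-1/2}\big).
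\]
Moreover, if $\phi_N$ solves \eqref{HNLS} with $\phi_N(0)=\phi_0$, then
\begin{equation}\label{depletion}
\sup_{t\in I_N}\Big(1-\langle\phi_N(t),\gamma_N^{(1)}(t)\phi_N(t)\rangle\Big)\le\frac CN .
\end{equation}

(ii) Let $\beta=1$ and $s>\frac12$. Then, with $c=\frac12\min(s-\frac12,\sigma_0)$ and an absolute constant $C_0$,
\[
\sup_{t\in I_N}\Tr\Big|\gamma_N^{(k)}(t)-|\phi(t)\rangle\langle\phi(t)|^{\otimes k}\Big|\le \sqrt k\,\big(CN^{-c}+C_0e_N\big).
\]
For $\psi_N(0)=\phi_0^{\otimes N}$ and $\sigma_0=s-\frac12$, one has $e_N\le CN^{-c}$.
\end{theorem}

The constant $C$ depends on $V,\beta,s,A,n_0,\sigma_0$ and on the solution $\phi$. Neither $V$ nor $\phi_0$ is assumed small. In part (i) the excited particles need no regularity at all.

\begin{corollary}[General Datum]\label{general}
Assume (a), and replace (b) by
\[
1-\langle\phi_0,\gamma_N^{(1)}(0)\phi_0\rangle=O(1/N).
\]
If $\beta=1$, assume also that $s>\frac12$ and that $e_N\to0$ for some $\sigma_0>0$. Then \eqref{limit} holds in trace norm, uniformly on $I_N$.
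\end{corollary}

One can take $I=[0,\infty)$ for data that are small in $\dot H^{1/2}$ \cite{CW}, and for all data if $s>4/5$ \cite{CKSTT}. In that case $\phi$ scatters to a state $\phi_+$, and the limits $N\to\infty$ and $t\to\infty$ can be taken together. This gives an $N$-body counterpart of the bi-scattering theorem of \cite{CH}.

\begin{corollary}[Scattering]\label{scatter}
In the setting of Corollary \ref{general} with $I=[0,\infty)$, let $t_N\to\infty$ at most polynomially. Then $e^{-it_N\Delta}\gamma_N^{(1)}(t_N)e^{it_N\Delta}\to|\phi_+\rangle\langle\phi_+|$ in trace norm.
\end{corollary}

We do not treat the single pair $(\beta,s)=(1,\frac12)$, superpolynomial times, or data in which the number of excited particles is merely $o(N)$. Also, the error in \cite{CH} is measured in an $H^1$ norm, so that result is not contained in ours.

Let us recall the existing approaches. The hierarchy method \cite{ESY1,ESY2,ESY3} combines compactness with a uniqueness theorem for the Gross-Pitaevskii hierarchy. Klainerman and Machedon \cite{KM} brought space-time estimates into the uniqueness proof, and uniqueness is now known below $H^1$ \cite{HTX}. The passage to the limit, on the other hand, uses bounds on the moments of $H_N/N$, as do the quantitative estimates of \cite{CH}.

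Pickl's counting method gives rates for all $\beta\le1$ when $\phi\in H^2$ and the energy per particle converges, uniformly in time under a decay assumption \cite{P2}. For small $\beta$ it can work with $L^\infty$ bounds on $\phi$ in place of the energy \cite{P1}. The Fock space method \cite{GV,RS,GMM} gives rates at $\beta=1$ \cite{BOS,BS} and a norm approximation for $\beta<1$ \cite{BNNS}, with $\phi_0\in H^4$. Recent extensions such as \cite{CLS,TV} also work at finite energy. Grillakis and Machedon \cite{GM} obtained Strichartz estimates close to $H^{1/2}$ for the Hartree-Fock-Bogoliubov system, which is an approximation of \eqref{Nbody}. We know of no earlier proof of \eqref{limit} below $H^1$ for $\beta\ge1/3$, or in $H^{1/2}$ for any $\beta>0$.

\subsection{Outline of the Proof}

In \S\ref{sec:N} we compare \eqref{Nbody} with \eqref{HNLS}. As in \cite{GMM,BOS}, we factor out a coherent state and a Bogoliubov transformation. We then write the interaction as a square, a device taken from the static theory \cite{BFS}. What remains of the generator is built from a few operators that can be estimated in $L^2_t$. These space-time bounds take the place of the energy.

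For $\beta<1$ the remaining interaction is small between Strichartz spaces. We iterate it many times and estimate the last term crudely, in the spirit of \cite{CH,BPPS}.

For $\beta=1$ it is not small, and a new argument is needed. The energy per particle is infinite, but the \emph{total} energy is much less than $N^2$ with high probability. After an energy cutoff as in \cite{ESY2}, the solution therefore has time frequency much less than $N^2$. At larger kinetic energies the equation is elliptic, and $V\ge0$ gives a bound that is uniform in the number of excitations. At smaller kinetic energies dispersion makes the interaction weak. Together these control the interaction energy of the excitations in $L^1_t$ (Lemma \ref{lem:B}).

In \S\ref{sec:pair} we estimate the Bogoliubov transformation at the critical regularity. In \S\ref{sec:HNLS} we compare \eqref{HNLS} with \eqref{NLS}.

\section{Comparing the $N$-body Dynamics and the H-NLS}\label{sec:N}

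Put $\nu=\sqrt v$, $w=1-f$ and $\delta=s-\frac12$. We have $0\le f\le1$ and
\begin{equation}\label{w}
Nw(z)=\int\frac{U(z')}{8\pi|z-z'|}\,dz'.
\end{equation}
Thus $0\le U\le V_N$. If $\beta=1$ then $\int U=b_0$. If $\beta<1$ then $w\lesssim N^{\beta-1}$, so $\int U=b_0+O(N^{\beta-1})$.

If $I$ is compact, local well-posedness extends $\phi$ a little beyond it. Hence we may work on an interval $J=[0,T]$, $T\le N^A+1$, which exceeds $I_N$ by a fixed length. All space-time norms are taken over $J$ unless stated otherwise.

For $\beta<1$ we take $\phi_N(0)=\phi_0$ and set $M=\infty$, $t_0=0$, $\theta=\one_{[0,\infty)}$. For $\beta=1$ we set
\[
\sigma=\tfrac14\min(\delta,\sigma_0),\quad M=N^{1-\sigma},\quad t_0=M^{-2},\quad\Lambda_1=N^{2-\sigma},\quad\Lambda=N^{2-\sigma/2},
\]
and take $\phi_N(0)=P_{\le M}\phi_0/\|P_{\le M}\phi_0\|_2$. In this case $\theta(t)=\theta_0(t/t_0)$, where $\theta_0$ is smooth and nondecreasing, vanishes on $(-\infty,\frac12]$ and equals $1$ on $[1,\infty)$. In both cases let
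\[
\Pi_z(t,X)=\one_J(t)\theta(t)\,\phi_N(t,X+\tfrac z2)\,\phi_N(t,X-\tfrac z2).
\]
A pair $(q,r)$ is admissible if $2/q+3/r=3/2$ and $2\le q\le\infty$.

\begin{proposition}\label{prop:H}
For large $N$ the following hold.

(i) $\|\phi_N-\phi\|_{L^\infty L^2}\lesssim M^{-s}+N^{-\beta s}+|\int U-b_0|$.

(ii) $\|\phi_N\|_{L^8L^4}\lesssim1$, and $\|\langle\nabla\rangle^\lambda\phi_N\|_{L^qL^r}\lesssim_\lambda\|\phi_N(0)\|_{H^\lambda}$ for $\lambda\ge0$ and admissible $(q,r)$.

(iii) Uniformly in $z,z'$, with the hat denoting the space-time Fourier transform,
\[
\big\|(1+|\tau|+|\xi|^2)^{s/2}\widehat{\Pi_z}\big\|_{L^2}\lesssim1,\qquad\|\Pi_z-\Pi_{z'}\|_{L^2}\lesssim|z-z'|^s.
\]

(iv) If $\beta=1$, then $\|\phi_N\|_{L^\infty L^\infty}\lesssim M^{1-\delta}$, $\|\partial_t^j\phi_N\|_{L^2L^\infty}\lesssim_jM^{2j}$ for $j\ge0$, and $\|\partial_t^j\phi_N\|_{L^\infty L^2}\lesssim_jM^{2j-s}$ for $j\ge1$.
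\end{proposition}

\begin{proof} See \S\ref{sec:HNLS}. \end{proof}

Let $\cN_+(t)=\sum_j(1-|\phi_N(t)\rangle\langle\phi_N(t)|)_j$. The goal of this section is the following.

\begin{theorem}\label{thm:N}
Under the hypotheses of Theorem \ref{main}, there are $N$-particle vectors $\tilde\psi_N(t)$ such that, uniformly on $I_N$,
\[
\|\cN_+^{1/2}\tilde\psi_N\|\le C,\qquad\|\psi_N-\tilde\psi_N\|\le\begin{cases}CN^{-1},&\beta<1,\\ CN^{-c}+C_0e_N,&\beta=1,\end{cases}
\]
where $C_0$ is an absolute constant.
\end{theorem}

\begin{proof} See \S\ref{sec:sub} and \S\ref{sec:GP}. \end{proof}

\begin{proof}[Proof of Theorem \ref{main} and its corollaries]
We have
\[
\Tr\big|\gamma_N^{(k)}-|\phi\rangle\langle\phi|^{\otimes k}\big|\le2\sqrt k\,\big(N^{-1/2}\|\cN_+^{1/2}\psi_N\|+\|\phi_N-\phi\|_2\big).
\]
Since $\cN_+\le N$, Theorem \ref{thm:N} and Proposition \ref{prop:H}(i) give both trace norm estimates and \eqref{depletion}.

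For the last claim of Theorem \ref{main}(ii), note that
\begin{equation}\label{trunc}
\sqrt N\,\|\phi_N(0)-\phi_0\|_2\lesssim\sqrt NM^{-s}\le N^{-\delta/2}.
\end{equation}
So $\phi_0^{\otimes N}$ is within $O(N^{-\delta/2})$ of $\phi_N(0)^{\otimes N}$. The energy of the latter state is
\[
\lesssim N\big(\|\nabla\phi_N(0)\|_2^2+\|\phi_N(0)\|_4^4\big)\lesssim NM^{2-2s}\le N^{2-2\delta}.
\]
Markov's inequality gives $e_N\lesssim N^{-\delta/2}$ when $\sigma_0=\delta$.

For Corollary \ref{general}, project $\psi_N(0)$ onto the subspace in (b) and normalize. This changes $\psi_N(t)$, its marginals and $e_N$ by $O(n_0^{-1/2})$. Let $N\to\infty$ and then $n_0\to\infty$. Corollary \ref{scatter} follows because $e^{-it\Delta}\phi(t)\to\phi_+$ in $L^2$.
\end{proof}

\subsection{The Generator}

We use the bosonic Fock space $\mathcal F$ over $L^2(\R^3)$, with vacuum $\Omega$, number operator $\cN$, and projection $\one_N$ onto the $N$-particle sector. Let
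\[
H=H_0+\frac12\iint v(x-y)\,a_x^*a_y^*a_ya_x,\qquad H_0=d\Gamma(-\Delta).
\]
Its restriction to the $N$-particle sector is $H_N$. Let $\cW(\varphi)=e^{a^*(\varphi)-a(\varphi)}$ and $\Phi=\sqrt N\phi_N$, so that $\cW(\Phi)^*a_x\cW(\Phi)=a_x+\Phi_x$.

Write $(a_x+\Phi_x)(a_y+\Phi_y)=f(x-y)\Phi_x\Phi_y+Y_{xy}$, where
\[
Y_{xy}=a_xa_y+\Phi_xa_y+\Phi_ya_x+w(x-y)\Phi_x\Phi_y,
\]
and expand the interaction. The cross terms that are linear in $a,a^*$ cancel against the kinetic and time derivative terms, by \eqref{HNLS}. Hence, if $i\partial_t\Psi=H\Psi$, then up to a real scalar $\cW(\Phi)^*\Psi$ evolves with the generator
\begin{equation}\label{G}
H_0+\frac12\iint\big(U(x-y)\phi_N(x)\phi_N(y)a_x^*a_y^*+\text{h.c.}\big)+\frac12\iint v(x-y)Y_{xy}^*Y_{xy}.
\end{equation}

Define one-body operators $\cV$, $h=-\Delta+\cV$ and $g$ by the kernels
\begin{align*}
\cV(x,y)&=(V_N*|\phi_N|^2)(x)\,\delta_0(x-y)+V_N(x-y)\phi_N(x)\overline{\phi_N(y)},\\
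g(x,y)&=\theta(t)U(x-y)\phi_N(x)\phi_N(y).
\end{align*}
Let $\mathbb U(t)$ be the propagator of $d\Gamma(h)+\frac12\iint(g\,a_x^*a_y^*+\text{h.c.})$, let $\mathbb U_0(t)$ be that of $d\Gamma(h)$, and put $\bT=\mathbb U\mathbb U_0^*$. Then
\[
A_x:=\bT^*a_x\bT=a_x+d_x,\qquad d_x=\int\big(\pp(x,y)a_y+\kk(x,y)a_y^*\big)dy.
\]
The Heisenberg equations read
\begin{equation}\label{pk}
i\partial_t\kk=h\kk+\kk h^T+g+g\bar\pp,\qquad i\partial_t\pp=[h,\pp]+g\bar\kk,\qquad\kk(0)=\pp(0)=0 .
\end{equation}
With $\rho(x)=\|\pp(x,\cdot)\|_2^2+\|\kk(x,\cdot)\|_2^2$, we have
\begin{equation}\label{d}
\|d_x\xi\|^2\le2\rho(x)\|(\cN+1)^{1/2}\xi\|^2 .
\end{equation}

The following expressions, in which $\nu$ and $w$ are evaluated at $x-y$, are regarded as operators from $\mathcal F$ to $L^2(\R^6;\mathcal F)$:
\begin{gather*}
\sB=\nu a_xa_y,\qquad\sC=\nu(\Phi_xA_y+\Phi_yA_x),\\
\sE=\nu(d_xa_y+d_ya_x+d_xd_y),\qquad\rr=\nu\big(\kk(y,x)+w\Phi_x\Phi_y\big).
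\end{gather*}
Since $[a_x,d_y]=\kk(y,x)$, we have $\nu\bT^*Y\bT=\sC+\sY$ with $\sY=\sB+\sE+\rr$. Also $\bT^*d\Gamma(\cV)\bT=\frac12\sC^*\sC$. Let $\cT=e^{i\omega(t)}\cW(\Phi)\bT$, with a real phase $\omega$ to be chosen and $\omega(0)=0$. By \eqref{G}, $u=\cT^*\Psi$ solves $i\partial_tu=\cK u$, where for $t\ge t_0$
\begin{equation}\label{K}
\cK=d\Gamma(h)+\cR+e(t),\qquad\cR=\tfrac12\big(\sC^*\sY+\sY^*\sC+\sY^*\sY\big).
\end{equation}
The real scalar $e(t)$ depends on the choice of $\omega$. Evolution equations are understood sector by sector in Duhamel form.

\begin{proposition}\label{prop:pair}
(i) For admissible $(q,r)$ with $q>2$,
\[
\|\pp\|_{L^q_tL^r_xL^2_y}+\|\kk\|_{L^q_tL^r_xL^2_y}\lesssim1.
\]

(ii) If $\beta<1$, then $\|\rr\|_{L^2_{t,x,y}}\lesssim N^{-(1-\beta)/3}$.

(iii) If $\beta=1$, then $\varepsilon(t):=\|v*\rho\|_\infty^{1/2}+\|\rr\|_{L^2_{x,y}}$ satisfies $\|\varepsilon\|_{L^2([t_0,T])}\lesssim N^{-\delta/4}$. Moreover,
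\[
\|\partial_t^j\pp\|_{L^\infty L^2}+\|\partial_t^j\kk\|_{L^\infty L^2}\lesssim_j\Lambda_1^j.
\]
\end{proposition}

\begin{proof} See \S\ref{sec:pair}. \end{proof}

By (i) with $q=\infty$, Lemma \ref{lem:Bog} applies to $\bT(t)$ uniformly. Since $\|\nu\|_\infty\lesssim N$ and $\|\Phi\|_2=\sqrt N$, we also have the crude bound
\begin{equation}\label{crude}
\|\cR\xi\|\lesssim N^4\|(\cN+1)^2\xi\|.
\end{equation}

Finally we embed the initial state in $\mathcal F$. If an $n$-particle vector $\xi$ is orthogonal to $\phi_N(0)$ in each variable, then
\[
\one_N\cW(\Phi(0))\xi=\Big(\frac{e^{-N}N^{N-n}}{(N-n)!}\Big)^{1/2}\frac{a^*(\phi_N(0))^{N-n}}{\sqrt{(N-n)!}}\,\xi .
\]
For $n\le n_0$ the first factor is comparable to $N^{-1/4}$. So each normalized $\psi$ with at most $n_0$ particles outside $\phi_N(0)$ has the form
\begin{equation}\label{embed}
\psi=N^{1/4}\one_N\cW(\Phi(0))\xi_0,\qquad\xi_0=\one(\cN\le n_0)\xi_0,\quad\|\xi_0\|\lesssim1 .
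\end{equation}

\subsection{Proof of Theorem \ref{thm:N} for $\beta<1$}\label{sec:sub}

Choose $\omega$ so that $e=0$, and let $\mu=N^{-(1-\beta)/3}$. For symmetric $n$-particle functions define, in the notation of Lemma \ref{lem:Str},
\[
\|\xi\|_{\mathcal X}=\|\xi\|_{L^\infty L^2}+\|\xi\|_{L^{8/3}L^4_{x_1}L^2}+\|\xi\|_{L^qL^r_{x_1-x_2}L^2},
\]
omitting the terms that make no sense for $n<2$. Here $(q,r)$ is admissible and $q>2$ is close to $2$. Let $\mathcal X'$ be the sum of the spaces with dual exponents, over all variables $x_j$ and $x_i-x_j$. For vectors with finitely many sectors we add the norms. In this subsection constants may depend on the number of sectors.

The operator $\cV$ is an average of translations multiplied by two factors of $\phi_N$. Hence it maps $L^4_xL^2$ to $L^{4/3}_xL^2$ with norm $O(\|\phi_N\|_4^2)$, which is bounded in $L^4_t$. We apply Lemma \ref{lem:Str} on a bounded number of intervals on which $\|\phi_N\|_{L^8L^4}$ is small. This gives
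\begin{equation}\label{lin}
\|\xi\|_{\mathcal X}\lesssim\|\xi(0)\|+\|(i\partial_t-d\Gamma(h))\xi\|_{\mathcal X'}.
\end{equation}

Let $1/\tilde r=1/2-1/r$. By \eqref{d} and the inequalities of H\"older and Young, at each time,
\begin{align*}
\|\sC\xi\|&\lesssim\|\phi_N\|_4\big(\|\xi\|_{L^4_{x_1}L^2}+\|\rho\|_2^{1/2}\|\xi\|\big),\\
\|\sE\xi\|&\lesssim\|\nu\|_3\|\rho\|_{6/5}^{1/2}\big(\|\xi\|_{L^4_{x_1}L^2}+\|\rho\|_2^{1/2}\|\xi\|\big),\\
\|\sB\xi\|&\lesssim\|\nu\|_{\tilde r}\|\xi\|_{L^r_{x_1-x_2}L^2}.
\end{align*}
By Proposition \ref{prop:pair}(i), $\|\rho\|_{6/5}^{1/2}$ is bounded in $L^8_t$ and $\|\rho\|_2^{1/2}$ is bounded in $L^{8/3}_t$. Since $\|\nu\|_3\sim N^{(\beta-1)/2}$, we can fix $q$ so close to $2$ that $T^{1/2-1/q}\|\nu\|_{\tilde r}\lesssim\mu$. With Proposition \ref{prop:pair}(ii) we obtain
\[
\|\sC\xi\|_{L^2_tL^2}\lesssim\|\xi\|_{\mathcal X},\qquad\|\sY\xi\|_{L^2_tL^2}\lesssim\mu\|\xi\|_{\mathcal X}.
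\]
Each summand of $\sC$ and $\sY$ was estimated by a single mixed norm. Hence the adjoints map $L^2_tL^2$ to $\mathcal X'$ with the same bounds, and $\|\cR\xi\|_{\mathcal X'}\lesssim\mu\|\xi\|_{\mathcal X}$.

Write $\psi_N(0)$ as in \eqref{embed}. Put $\xi^{(0)}=\mathbb U_0\xi_0$ and
\[
(i\partial_t-d\Gamma(h))\xi^{(j)}=\cR\xi^{(j-1)},\qquad\xi^{(j)}(0)=0 .
\]
Then $\xi^{(j)}$ has at most $n_0+4j$ particles, and $\|\xi^{(j)}\|_{\mathcal X}\lesssim_j\mu^j$ by \eqref{lin}. The sum $\xi=\sum_{j\le l}\xi^{(j)}$ solves $i\partial_t\xi=\cK\xi-\cR\xi^{(l)}$. By \eqref{crude},
\[
\|\cR\xi^{(l)}\|_{L^1L^2}\lesssim_lN^{4+A}\mu^l\le N^{-2}
\]
for a suitable $l$ independent of $N$. Set $\tilde\psi_N=N^{1/4}\one_N\cT\xi$. Unitarity of $e^{-itH_N}$ gives $\|\psi_N-\tilde\psi_N\|\lesssim N^{-1}$. Since $\cN_+$ commutes with $\one_N$ and $\cW(\Phi)$, Lemmas \ref{lem:proj} and \ref{lem:Bog} give
\[
\|\cN_+^{1/2}\tilde\psi_N\|\lesssim\|(\cN+1)^{3/2}\bT\xi\|\lesssim1 .
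\]
This proves Theorem \ref{thm:N} for $\beta<1$. The same lemmas, applied to $\xi-\xi^{(0)}$, also yield a Bogoliubov norm approximation for $H^{1/2}$ data:
\[
\sup_{t\in I_N}\big\|\psi_N(t)-e^{i\omega(t)}N^{1/4}\one_N\cW(\Phi(t))\mathbb U(t)\xi_0\big\|\lesssim N^{-(1-\beta)/3}.
\]

\subsection{Proof of Theorem \ref{thm:N} for $\beta=1$}\label{sec:GP}

Rotate $\phi_0$ to $\phi_N(0)$ in the plane that they span, and let $\psi'$ be the image of $\psi_N(0)$ under the $N$-fold tensor power of this rotation. The generator of the tensor power has norm $O(\sqrt N)$ on the subspace in (b). So \eqref{trunc} gives $\|\psi'-\psi_N(0)\|\lesssim N^{-\delta/2}$. Write $\psi'$ as in \eqref{embed}.

Fix $\chi(x)=\int\hat\chi(t)e^{itx}dt$ with $\hat\chi\in C_c^\infty(-1,1)$ and $\chi(0)=1$. Define
\[
\Psi(t)=\chi(H/\Lambda_1)e^{-itH}\cW(\Phi(0))\xi_0,\qquad\tilde\psi_N=N^{1/4}\one_N\Psi,\qquad u=\cT^*\Psi .
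\]
Then $\|H^j\Psi\|\lesssim_j\Lambda_1^j$. Since $|1-\chi(x)|\lesssim\min(1,|x|)$,
\[
\|\psi_N(t)-\tilde\psi_N(t)\|\le CN^{-\delta/2}+CN^{\sigma-\sigma_0}+C_0e_N .
\]
This is the required bound. It remains to count the excitations in $\Psi$.

Let $L=N^{\sigma/1000}$, fix an integer $j_0\ge2000/\sigma$, and put
\[
G(n)^2=(n+1)^{j_0-1}e^{-n/L},\qquad F(n)=\sum_{l=0}^nG(l)^2,\qquad\|\xi\|_F=\|F(\cN)^{1/2}\xi\|.
\]
We abbreviate $G=G(\cN)$. The weights satisfy
\begin{equation}\label{weights}
\begin{gathered}
F(n)\sim\min(n+1,L)^{j_0},\qquad G(n+1)\sim G(n),\\
(n+1)^\lambda G(n)^2\lesssim L^{\lambda-1}F(n)\quad(\lambda\ge1).
\end{gathered}
\end{equation}
Splitting $\xi$ at $\cN=L$ and using Lemma \ref{lem:Bog}, we see that $\bT^{\pm1}$ and $\cW(\varphi)$ with $\|\varphi\|_2\lesssim1$ are uniformly bounded for $\|\cdot\|_F$. We will prove
\begin{equation}\label{goal}
\sup_{t\in I_N}\|u(t)\|_F\lesssim1 .
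\end{equation}

This suffices. By \eqref{goal}, the part of $\bT u$ with $\cN>L$ has norm $O(L^{-j_0/2})=O(N^{-1})$. It contributes $O(N^{1/2}N^{1/4}N^{-1})$ to $\|\cN_+^{1/2}\tilde\psi_N\|$. The part with $\cN\le L$ contributes $O(1)$ by Lemma \ref{lem:proj}.

\subsubsection{Short Times}

\begin{lemma}\label{lem:short}
We have $\|u(0)\|_F\lesssim1$. If $t,t'\in J$ and $|t-t'|\le2t_0$, then $\|u(t')\|_F\lesssim\|u(t)\|_F$.
\end{lemma}

\begin{proof}
Freeze $\Phi=\Phi(t)$. The terms of $\cW(\Phi)^*H\cW(\Phi)$ that do not commute with $\cN$ are linear, quadratic and cubic. By Proposition \ref{prop:H} and Sobolev embedding, their coefficients are bounded respectively by
\begin{gather*}
\sqrt N\big(\|\Delta\phi_N\|_2+\|\phi_N\|_6^3\big)\lesssim\sqrt NM^{2-s},\\
\|V_N\|_2\|\phi_N\|_4^2\lesssim N^{3/2}M^{1-s},\qquad\|v\|_2\|\Phi\|_\infty\lesssim NM^{1-\delta}.
\end{gather*}
All three are $O(N^{2-\delta})$. By \eqref{weights}, every $\xi$ evolving under $\cW(\Phi)^*H\cW(\Phi)$ satisfies
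\[
\Big|\frac d{dt'}\|\xi\|_F^2\Big|\lesssim N^{2-\delta}\|(\cN+1)^{3/4}G\xi\|^2\lesssim N^{2-\delta}L^{1/2}\|\xi\|_F^2 .
\]
Now $t_0N^{2-\delta}L^{1/2}\le1$, and $\|\Phi(t')-\Phi(t)\|_2\lesssim t_0\sqrt NM^{2-s}\le1$. This proves the second claim. For the first, note that $\chi(H/\Lambda_1)$ is an integral of $e^{it'H}$ over $|t'|\le\Lambda_1^{-1}\le t_0$, against a measure of bounded mass.
\end{proof}

\subsubsection{The Time Frequency}

Put $\alpha(t)=\|\phi_N(t)\|_\infty$, redefine $\varepsilon=0$ on $[0,t_0)$, and set
\[
m(t)=\alpha(t)+L\varepsilon(t),\qquad\mathfrak a(t)=1+\sup_{0\le t'\le t}\|u(t')\|_F .
\]
Then $\alpha\lesssim M^{1-\delta}$ and $\|m\|_{L^2}\lesssim1$. For $t\ge t_0$, \eqref{d} and Lemma \ref{lem:Bog} give
\begin{equation}\label{Z}
\|\sC\xi\|\lesssim\alpha\|(\cN+1)^{1/2}\xi\|,\qquad\|(\sE+\rr)\xi\|\lesssim\varepsilon\|(\cN+1)\xi\| .
\end{equation}
Let $\sZ=\sC+\sE+\rr$ and $\tilde u=\one(\cN\le L^2)Gu$. On sectors with $\cN\ge L^2-4$ the weight $G$ is $O(N^{-\infty})$, even after multiplication by powers of $\cN$. By the crude bounds behind \eqref{crude}, such sectors contribute $O(N^{-\infty})$ to every estimate below. Since $T\le N^A+1$, we omit these contributions.

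\begin{lemma}\label{lem:time}
The phase $\omega$ can be chosen so that $e\ge-C\varepsilon(\alpha+\varepsilon)$ for $t\ge t_0$, and
\[
\|\partial_t^j\tilde u\|\lesssim_jL^{j_0}(L^2\Lambda_1)^j\qquad\text{for all }j\ge0.
\]
\end{lemma}

\begin{proof}
The operator $D=\cT^*i\partial_t\cT$ is a polynomial of degree two in $a,a^*$. Choose $\omega$ so that its normal ordered form has no scalar term. The other coefficients are determined by $i\partial_t(A_x+\Phi_x)=[A_x,D]$. They are products of one of $\partial_t\Phi,\partial_t\pp,\partial_t\kk$ with one of $1+\pp,\kk$, up to conjugates and transposes. Propositions \ref{prop:H}(iv) and \ref{prop:pair}(iii) therefore give
\[
\|(\partial_t^jD)\xi\|\lesssim_j\Lambda_1^{j+1}\|(\cN+1)\xi\|.
\]
Now differentiate $i\partial_tu=\cT^*H\Psi-Du$ repeatedly. The derivative bound follows because $\|H^l\Psi\|\lesssim\Lambda_1^l$ and $D$ changes $\cN$ by at most two.

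Next, $\cK=\cT^*H\cT-D$ and $H\ge0$, so $\langle\Omega,\cK\Omega\rangle\ge0$. By \eqref{K}, $e\ge-\langle\Omega,\cR\Omega\rangle$. Since $\sB\Omega=0$, the bound on $e$ follows from \eqref{Z}.
\end{proof}

\subsubsection{The Interaction Energy of the Excitations}

\begin{lemma}\label{lem:B}
For $t_1\in I_N$ with $t_1\ge2t_0$,
\[
\int_{2t_0}^{t_1}\|\sB\tilde u\|^2dt\lesssim\int_0^{t_1}m^2\mathfrak a^2dt+N^{-\sigma/5}\mathfrak a(t_1)^2 .
\]
\end{lemma}

\begin{proof}
We rewrite \eqref{K} as
\begin{equation}\label{K2}
\cK=H_0+e+\tfrac12\sB^*(\sB+\sZ)+\tfrac12\sZ^*(\sB+\sZ)-\tfrac12\sC^*\sC+d\Gamma(\cV).
\end{equation}
Multiply the equation for $u$ by $\one(\cN\le L^2)G$, which commutes with $H_0$ and $\sB^*\sB$. For $t\ge t_0$ we get
\begin{equation}\label{ut}
i\partial_t\tilde u=(H_0+e)\tilde u+\tfrac12\sB^*(\sB\tilde u+\zeta)+R.
\end{equation}
Here $\zeta$ comes from $\sB^*\sZ$, and $R$ from the last three terms of \eqref{K2}. By \eqref{weights}, \eqref{Z} and $\|\cV\|_{op}\lesssim\alpha^2$,
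\begin{equation}\label{zR}
\|\zeta\|\lesssim m\mathfrak a,\qquad\|R\|\lesssim Lm\big(\|\sB\tilde u\|+m\mathfrak a\big).
\end{equation}

Let $0\le\vartheta\le1$ be a smooth function of $t$, supported in $[t_0,t_1+t_0]$ and equal to $1$ on $[2t_0,t_1]$, with $|\vartheta^{(j)}|\lesssim_jt_0^{-j}$. By Lemma \ref{lem:short}, $\mathfrak a\lesssim\mathfrak a_1:=\mathfrak a(t_1)$ on its support. Put
\[
X=\|\vartheta\sB\tilde u\|_{L^2_tL^2}<\infty,\qquad\sP=\one(H_0\le\Lambda),\qquad\sQ=1-\sP .
\]

\emph{Low kinetic energy.} Take $(q,r)$ admissible with $q>2$ close to $2$, and let $1/\tilde r=1/2-1/r$. On a sector with at most $L^2$ particles, Bernstein's inequality in $x_1-x_2$ gives
\[
\|\sB\sP\xi\|\lesssim L^2\|\nu\|_2\Lambda^{3/(2r)}\|\sP\xi\|_{L^r_{x_1-x_2}L^2}.
\]
Remove $e$ from \eqref{ut} by a phase, and apply Lemma \ref{lem:Str} to $\vartheta\tilde u$. The source $\sB^*(\cdots)$ is a sum over pairs of terms with a factor $\nu(x_i-x_j)$, which we place in $L^{q'}L^{r'}_{x_i-x_j}L^2$. The sources $\vartheta R$ and $\vartheta'\tilde u$ go in $L^1L^2$. Summing the squares over the sectors and using \eqref{zR},
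\[
\|\vartheta\sB\sP\tilde u\|_{L^2_tL^2}\lesssim L^6\,T^{\frac12-\frac1q}\|\nu\|_2\Lambda^{\frac3{2r}}\big(1+T^{\frac12-\frac1q}\|\nu\|_{\tilde r}\big)(X+\mathfrak a_1).
\]
At $(q,r)=(2,6)$ we have $\|\nu\|_2\Lambda^{1/4}\sim N^{-\sigma/8}$ and $\|\nu\|_3\sim1$. Hence, for $q$ close enough to $2$,
\begin{equation}\label{soft}
\|\vartheta\sB\sP\tilde u\|_{L^2_tL^2}\lesssim N^{-\sigma/10}(X+\mathfrak a_1).
\end{equation}

\emph{High kinetic energy.} Pair \eqref{ut} with $\vartheta^2\sQ\tilde u$, take the real part and integrate in time. On the left we use Plancherel's theorem in $t$ and $|\tau|\le\Lambda/2+C_j\Lambda^{1-2j}\tau^{2j}$. Since $L^2\Lambda_1\le N^{-\sigma/4}\Lambda$, Lemma \ref{lem:time} with $j$ large gives
\[
\Re\int\langle\vartheta\sQ\tilde u,i\partial_t(\vartheta\sQ\tilde u)\rangle dt\le\frac\Lambda2\|\vartheta\sQ\tilde u\|_{L^2_tL^2}^2+CN^{-1}.
\]
On the right, $\langle\sQ\tilde u,H_0\tilde u\rangle\ge\Lambda\|\sQ\tilde u\|^2$. This pairing is legitimate because \eqref{ut} shows that $H_0\tilde u\in\mathcal F$. Writing $\sB\sQ\tilde u=\sB\tilde u-\sB\sP\tilde u$, we also have
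\[
\Re\langle\sB\sQ\tilde u,\sB\tilde u+\zeta\rangle\ge\tfrac12\|\sB\tilde u\|^2-C\|\zeta\|^2-C\|\sB\sP\tilde u\|^2 .
\]
The constants here do not depend on the number of particles, thanks to the sign of $V$. By Lemma \ref{lem:time}, the term with $e$ is at least $-CN^{-\delta/4}\mathfrak a_1^2$. Finally, insert $m=\alpha+L\varepsilon$ in \eqref{zR}:
\[
\int\vartheta^2\|\sQ\tilde u\|\|R\|dt\le\frac\Lambda2\|\vartheta\sQ\tilde u\|_{L^2_tL^2}^2+C\Big(\frac{L^2M^2}\Lambda+L^2\|\varepsilon\|_{L^2}\Big)(X^2+\mathfrak a_1^2).
\]
The factor in large parentheses is $O(N^{-\sigma/5})$. Collecting these bounds and using \eqref{soft},
\[
X^2\lesssim\int\vartheta^2m^2\mathfrak a^2dt+N^{-\sigma/5}(X^2+\mathfrak a_1^2).
\]
We absorb $X^2$ on the left. The lemma follows, since
\[
\int_{t_1}^{t_1+t_0}m^2dt\lesssim M^{-2\delta}+L^2N^{-\delta/2}\lesssim N^{-\sigma/5}.\qedhere
\]
\end{proof}

\subsubsection{Proof of \eqref{goal}}

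In \eqref{K2}, the terms $H_0$, $e$, $\sB^*\sB$ and $d\Gamma(\cV)$ commute with $F(\cN)$. Split $\sB$, $\sC$ and $\sZ$ into components $X_j$ that change $\cN$ by $j$, $|j|\le2$. For two such components,
\[
\langle u,[(X'_{l})^*X_j,F(\cN)]u\rangle=\langle X'_lu,(F(\cN-j)-F(\cN-l))X_ju\rangle.
\]
By \eqref{weights} this is $O(\|X_l'Gu\|\|X_jGu\|)$. Thus \eqref{Z} gives, for $t\ge t_0$,
\[
\frac d{dt}\|u\|_F^2\lesssim m\mathfrak a\big(\|\sB\tilde u\|+m\mathfrak a\big).
\]
By Lemmas \ref{lem:short} and \ref{lem:B},
\[
\mathfrak a(t_1)^2\lesssim1+\int_0^{t_1}m^2\mathfrak a^2dt+N^{-\sigma/5}\mathfrak a(t_1)^2,\qquad t_1\in I_N .
\]
Since $\|m\|_{L^2}\lesssim1$, Gronwall's inequality proves \eqref{goal}. This completes the proof of Theorem \ref{thm:N}.

\section{Estimates for the Pair Excitation}\label{sec:pair}

In this section we prove Proposition \ref{prop:pair}. Write $\kk=\kk_0+\kk_1$, where
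\begin{equation}\label{k0}
(i\partial_t+\Delta_x+\Delta_y)\kk_0=U(z)\Pi_z(t,X),\qquad z=x-y,\quad X=\tfrac{x+y}2,
\end{equation}
and $\kk_0=0$ for $t\le0$. The kernel $\kk_0$ is symmetric. For $\mathbf h\in\R^6$ let $D_{\mathbf h}$ be translation by $\mathbf h$ minus the identity. The next lemma is the bound on the number of collisions, and it is where $s\ge1/2$ is needed.

\begin{lemma}\label{lem:k0}
For admissible $(q,r)$ with $q>2$,
\[
\|\kk_0\|_{L^q_tL^r_xL^2_y}\lesssim1,\qquad\|D_{\mathbf h}\kk_0\|_{L^q_tL^r_xL^2_y}\lesssim|\mathbf h|^\delta .
\]
\end{lemma}

\begin{proof}
Since $\|U\|_1\lesssim1$, it suffices to treat a source $\delta_0(x-y-z)S(t,x)$, where $z$ is fixed and $S$ is a translate of $\Pi_z$. Decompose $S=\sum_{K\ge1}S_K$ dyadically in $(1+|\tau|+|\xi|^2)^{1/2}$. By Proposition \ref{prop:H}(iii), $c_K=K^s\|S_K\|_{L^2}$ is bounded in $\ell^2$. Let $\kk^{K,K'}$ be the solution with source $S_K$ that vanishes at $t=-\infty$, localized to $y$-frequency $\langle\eta\rangle\sim K'$. We claim that
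\begin{equation}\label{dyadic}
\|\kk^{K,K'}\|_{L^q_tL^r_xL^2_y}\lesssim\min\Big(\frac{K'}K,\frac K{K'}\Big)^{1/2}K^{-\delta}c_K .
\end{equation}

Suppose that $K'\lesssim K$. For fixed $\xi$, the level sets of $\eta\mapsto|\xi-\eta|^2+|\eta|^2$ are spheres. On a sphere of radius $\ell$ the gradient has length $4\ell$, and the part inside $|\eta|\lesssim K'$ has area $O(\min(\ell,K')^2)$. By the coarea formula,
\[
\iint_{|\eta|\lesssim K'}\big|\hat S(|\xi-\eta|^2+|\eta|^2,\xi)\big|^2d\eta\,d\xi\lesssim K'\|S\|_{L^2}^2
\]
for any $S\in L^2$. The left side is the squared $L^2$ norm of the Duhamel integral over all of $\R$. The homogeneous Strichartz estimate and the Christ-Kiselev lemma \cite{CK}, which applies because $q>2$, bound the norm in \eqref{dyadic} by $(K')^{1/2}\|S_K\|_{L^2}$.

Suppose that $K'\gg K$. After a Fourier transform in $y$, the solution is, up to a factor of modulus one, the multiplier $(\tau-|\xi-\eta|^2-|\eta|^2)^{-1}$ applied to $S_K$. On the Fourier support of $S_K$ this multiplier is $(K')^{-2}$ times a bump function adapted to the parabolic scale $K$, uniformly in $\eta$. Hence the solution is bounded pointwise by $(K')^{-2}\varpi_K*|S_K|$, where $\varpi_K(t,x)=K^5\varpi(K^2t,Kx)$ and $\varpi$ decays rapidly. The $L^2_\eta$ norm costs $(K')^{3/2}$, and Young's inequality from $L^2L^2$ to $L^qL^r$ costs $K$. The resulting bound is $K(K')^{-1/2}\|S_K\|_{L^2}$. This proves \eqref{dyadic}.

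We sum over $K$ by the triangle inequality. We sum over $K'$ in $\ell^2$, using orthogonality in $L^2_y$ and $q,r\ge2$. Schur's test then gives the first estimate. Applying $D_{\mathbf h}$ multiplies \eqref{dyadic} by $O(|\mathbf h|^\delta\max(K,K')^\delta)$, and the sums still converge because $\delta<1/2$.
\end{proof}

\begin{lemma}\label{lem:static}
$\|\nu(z)(\kk_0+Nw(z)\Pi_z)\|_{L^2_{t,x,y}}\lesssim N^{-\frac12+\beta(1-s)}$.
\end{lemma}

\begin{proof}
We have $\Delta_x+\Delta_y=\frac12\Delta_X+2\Delta_z$. Taking the Fourier-Laplace transform of \eqref{k0} in $(t,X)$,
\[
\hat\kk_0(\tau,\xi,z)=-\int\frac{e^{i\kappa|z-z'|}}{8\pi|z-z'|}U(z')\widehat{\Pi_{z'}}(\tau,\xi)\,dz',\qquad2\kappa^2=\tau-\tfrac12|\xi|^2,
\]
with $\operatorname{Im}\kappa\ge0$. We compare this with \eqref{w}, using $|e^{i\kappa\ell}-1|\lesssim(|\kappa|\ell)^s$ and both parts of Proposition \ref{prop:H}(iii):
\[
\|\kk_0(\cdot,\cdot,z)+Nw(z)\Pi_z\|_{L^2_{t,X}}\lesssim\int U(z')|z-z'|^{s-1}dz'\lesssim N^{\beta(1-s)}.
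\]
It remains to note that $\|\nu\|_2\lesssim N^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pair}]
By \eqref{pk},
\begin{align*}
(i\partial_t+\Delta_x+\Delta_y)\kk_1&=\cV\kk+\kk\cV^T+g\bar\pp,\\
(i\partial_t+\Delta_x-\Delta_y)\pp&=\cV\pp-\pp\cV+g\bar\kk .
\end{align*}
In each term on the right, $\cV$ or $g$ acts on one variable, and maps $L^{8/3}L^4L^2$ to $L^{8/5}L^{4/3}L^2$ in that variable with norm $O(\|\phi_N\|_{L^8L^4}^2)$. We subdivide $J$ as for \eqref{lin} and use Lemmas \ref{lem:Str} and \ref{lem:k0}. For every admissible pair with $q>2$, this bounds $\pp$ and $\kk_1$ in $L^qL^r_xL^2$ and $L^qL^r_yL^2$, and bounds $\kk_1$ in $L^qL^r_{x-y}L^2$. Part (i) follows.

For $t\ge t_0$,
\[
\rr=\nu(\kk_0+Nw\Pi_z)+\nu\,\kk_1(y,x).
\]
If $\beta<1$, the first term is $O(N^{(\beta-1)/2})$ by Lemma \ref{lem:static}. The second is $O(T^{1/2-1/q}\|\nu\|_{\tilde r})$, where $1/\tilde r=1/2-1/r$. Taking $q$ close to $2$ proves (ii).

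Let $\beta=1$. The first term of $\rr$ is now $O(N^{-\delta})$. By Proposition \ref{prop:H}(ii) and Sobolev embedding, $\langle\nabla\rangle^\delta\phi_N$ is bounded in $L^8L^4$. We apply $D_{\mathbf h}$ to the system above and repeat the argument. It shows that $D_{\mathbf h}\pp$ and $D_{\mathbf h}\kk_1$ are $O(|\mathbf h|^\delta)$ in the same norms.

Define $r_1$ by $3/r_1=1/2-\delta/2$. Take $q$ so close to $2$ that $3/r-3/r_1<\delta$ and $T^{1/2-1/q}\lesssim N^{\delta/4}$. By a Littlewood-Paley decomposition and Bernstein's inequality, the bounds for $\pp,\kk_0,\kk_1$ then hold with $r_1$ in place of $r$. For $1/\tilde r_1=1/2-1/r_1$ we have $\|\nu\|_{\tilde r_1}\sim N^{-\delta/2}$. H\"older's inequality gives
\[
\|v*\rho\|_\infty^{1/2}+\|\nu\kk_1\|_{L^2}\lesssim N^{-\delta/2}\big(\|\rho^{1/2}\|_{r_1}+\|\kk_1\|_{L^{r_1}_{x-y}L^2}\big),
\]
and hence $\|\varepsilon\|_{L^2([t_0,T])}\lesssim N^{-\delta/4}$.

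Finally, Proposition \ref{prop:H}(iv) gives
\[
\int_J\big(\|\partial_t^j\cV\|_{op}+\|\partial_t^jg\|_{op}\big)dt\lesssim_jM^{2j},\qquad\|\partial_t^jg\|_{L^1L^2}\lesssim_jN^{3+A}M^{2j}.
\]
The kernels $\pp,\kk$ vanish near $t=0$. Differentiate \eqref{pk} $j$ times in $t$. Induction and Gronwall's inequality yield $\|\partial_t^j(\pp,\kk)\|_{L^\infty L^2}\lesssim_jN^{3+A}M^{2j}$. We interpolate this bound, for very large $j$, with $\|(\pp,\kk)\|_{L^\infty L^2}\lesssim1$, by the Landau-Kolmogorov inequality on $(-\infty,T]$. The result is $\|\partial_t^j(\pp,\kk)\|_{L^\infty L^2}\lesssim_j(N^\sigma M^2)^j=\Lambda_1^j$.
\end{proof}

\section{Comparing H-NLS and NLS}\label{sec:HNLS}

We now prove Proposition \ref{prop:H}. Write $\mathcal U(\varphi)=(U*|\varphi|^2)\varphi$. This is an average of products of translates of $\varphi$ and $\bar\varphi$. It therefore obeys the H\"older and fractional Leibniz estimates of a cubic term, uniformly in $N$.

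\begin{proof}[Proof of (i) and (ii)]
The dispersive and Hardy-Littlewood-Sobolev inequalities give
\[
\Big\|\int_0^te^{i(t-t')\Delta}S(t')\,dt'\Big\|_{L^8L^4}\lesssim\|S\|_{L^{8/3}L^{4/3}}.
\]
Also $\|e^{it\Delta}\varphi\|_{L^8L^4}\lesssim\|\varphi\|_{H^{1/2}}$. Since translations are continuous on $L^4_tL^2_x$, the error $\mathcal E=\mathcal U(\phi)-b_0|\phi|^2\phi$ tends to zero in $L^{8/3}L^{4/3}$. Moreover $\phi_N(0)\to\phi_0$ in $H^{1/2}$. Divide $J$ into a bounded number of intervals on which $\|\phi\|_{L^8L^4}$ is small. A continuity argument on successive intervals gives $\|\phi_N-\phi\|_{L^8L^4}\to0$.

Next,
\[
\|\langle\nabla\rangle^\lambda\mathcal U(\phi_N)\|_{L^{8/5}L^{4/3}}\lesssim\|\phi_N\|_{L^8L^4}^2\|\langle\nabla\rangle^\lambda\phi_N\|_{L^{8/3}L^4}.
\]
The Strichartz estimates \cite{KT} and another subdivision prove (ii), and the same bounds for $\phi$ with $\lambda\le s$. Applied to the difference equation, they give
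\[
\|\phi_N-\phi\|_{L^\infty L^2}\lesssim M^{-s}+\|\mathcal E\|_{L^{8/5}L^{4/3}}\lesssim M^{-s}+\big\|U*|\phi|^2-b_0|\phi|^2\big\|_{L^2L^2}.
\]
Now $\|\langle\nabla\rangle^s|\phi|^2\|_{L^2L^2}\lesssim\|\phi\|_{L^8L^4}\|\langle\nabla\rangle^s\phi\|_{L^{8/3}L^4}\lesssim1$, and $U$ is supported in $|x|\lesssim N^{-\beta}$. This proves (i).
\end{proof}

\begin{proof}[Proof of (iii)]
The product estimate just used gives the spatial regularity of $\Pi_z$ and the bound on $\Pi_z-\Pi_{z'}$. For the regularity in time, put
\[
c_K=K^s\big(\|P_K\phi_N\|_{L^2L^6}+K^{-2}\|\partial_tP_K\phi_N\|_{L^2L^6}\big),
\]
where $P_K$, $K\geq1$, are the inhomogeneous Littlewood-Paley projections. The endpoint Strichartz estimate, the equation and Bernstein's inequality give
\[
c_K\lesssim K^s\|P_K\phi_N(0)\|_2+K^s\|P_K\mathcal U(\phi_N)\|_{L^2L^{6/5}}.
\]
We also have
\[
\|\langle\nabla\rangle^s\mathcal U(\phi_N)\|_{L^2L^{6/5}}\lesssim\|\langle\nabla\rangle^s\phi_N\|_{L^2L^6}\|\phi_N\|_{L^\infty L^3}^2\lesssim1.
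\]
As $6/5\le2$, the square function estimate gives $\sum c_K^2\lesssim1$. Thus, with norms taken over $J\cap(J-t')$,
\[
\int\frac{\|\phi_N(\cdot+t')-\phi_N\|_{L^2L^6}^2}{|t'|^{1+s}}dt'\lesssim\int\Big(\sum_K\min(1,|t'|K^2)K^{-s}c_K\Big)^2\frac{dt'}{|t'|^{1+s}}\lesssim1 .
\]
Placing the other factor in $L^\infty L^3$, we see that any product of two spatial translates of $\phi_N$ is bounded in $H^{s/2}(J;L^2)$. Since $s/2<1/2$, extension by zero and multiplication by the indicator of a half-line are bounded on $H^{s/2}$. The function $\theta$ is an average of such indicators. Hence $\Pi_z$ is bounded in $H^{s/2}(\R;L^2)$.
\end{proof}

\begin{proof}[Proof of (iv)]
We have $\|\phi_N(0)\|_{H^\lambda}\lesssim M^{\lambda-s}$ for $\lambda\ge s$. By (ii), the embedding $W^{s,6}\subset L^\infty$ and interpolation,
\[
\|\nabla^l\phi_N\|_{L^2L^\infty}\lesssim M^l,\qquad\|\nabla^l\phi_N\|_{L^\infty L^\infty}\lesssim M^{l+1-\delta}.
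\]
By \eqref{HNLS}, $\partial_t^j\phi_N$ is a sum of averaged products of $2i+1$ factors carrying $2(j-i)$ derivatives in total. For the $L^2L^\infty$ bound, put one factor in that space and the others in $L^\infty L^\infty$. For the $L^\infty L^2$ bound, put a differentiated factor in $L^\infty L^2$. If there is none, use $\|\phi_N\|_6^3\lesssim M^{2-s}$ for three of the factors.
\end{proof}

\appendix
\section{Misc. Estimates}

\subsection{Strichartz Estimates in Mixed Variables}

Norms of the following kind were used in \cite{CH2,GM}. Let $\mathcal L=\sum_{j=1}^n\pm\Delta_{x_j}$. By a \emph{variable} we mean either some $x_j$, or a difference $x_i-x_j$ for which the two Laplacians have the same sign. For a variable $y$, the norm $L^r_yL^2$ is the $L^2$ norm in the remaining coordinates, followed by the $L^r$ norm in $y$. In the case of a difference, the remaining coordinates include $(x_i+x_j)/2$.

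\begin{lemma}\label{lem:Str}
Let $(q,r)$ and $(q_1,r_1)$ be admissible with $q,q_1>2$, and let $y,y_1$ be variables. Let $\sP$ be the identity or any orthogonal projection commuting with $\mathcal L$. If $(i\partial_t+\mathcal L)u=S$, then
\[
\|\sP u\|_{L^q_tL^r_yL^2}\lesssim\|u(0)\|_{L^2}+\|S\|_{L^{q_1'}_tL^{r_1'}_{y_1}L^2},
\]
with a constant independent of $n$ and of the time interval.
\end{lemma}

\begin{proof}
The flow is a three-dimensional Schr\"odinger flow in $y$, tensored with a unitary group in the remaining coordinates. The homogeneous estimate is therefore the Hilbert space valued Strichartz estimate \cite{KT}. Compose it with $\sP$ and with the dual estimate in $y_1$. Since $q_1'<q$, the Christ-Kiselev lemma \cite{CK} gives the retarded estimate.
\end{proof}

\subsection{Fock Space Estimates}

\begin{lemma}\label{lem:Bog}
Let $\mathbb S$ be $\cW(\varphi)$ with $\|\varphi\|_2\lesssim1$, or $\bT^{\pm1}$ with $\|\pp\|_{L^2}+\|\kk\|_{L^2}\lesssim1$. Then $\|(\cN+1)^\lambda\mathbb S\xi\|\lesssim_\lambda\|(\cN+1)^\lambda\xi\|$ for $\lambda\ge0$.
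\end{lemma}

\begin{proof}
The operator $\mathbb S^*\cN\mathbb S$ is a polynomial of degree two in $a,a^*$. It changes $\cN$ by at most two and has norm $O(n+1)$ on the $n$-particle sector. Taking powers proves the claim for integer $\lambda$, and interpolation gives the rest.
\end{proof}

The last lemma is a variant of an estimate of Rodnianski and Schlein \cite{RS}.

\begin{lemma}\label{lem:proj}
If $\|\Phi\|_2^2=N$, then $\|\one_N\cW(\Phi)\xi\|\lesssim N^{-1/4}\|(\cN+1)\xi\|$.
\end{lemma}

\begin{proof}
Using $[a(\varphi),\cW(\varphi)]=\|\varphi\|_2^2\cW(\varphi)$ twice, we find
\[
|\langle\xi,\cW(\varphi)\xi'\rangle|\lesssim(1+\|\varphi\|_2^2)^{-1}\|(\cN+1)\xi\|\|(\cN+1)\xi'\|.
\]
We have $\one_N=\frac1{2\pi}\int_{-\pi}^\pi e^{i\lambda(\cN-N)}d\lambda$. Up to a phase, $\cW(\Phi)^*e^{i\lambda\cN}\cW(\Phi)$ equals $\cW((e^{i\lambda}-1)\Phi)e^{i\lambda\cN}$. Therefore
\[
\|\one_N\cW(\Phi)\xi\|^2\lesssim\int_{-\pi}^\pi\frac{d\lambda}{1+N\lambda^2}\,\|(\cN+1)\xi\|^2\lesssim N^{-1/2}\|(\cN+1)\xi\|^2.\qedhere
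\]
\end{proof}

\end{document}
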